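\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{nota}{Notation}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\sha}{\mathbin{\sqcup\!\sqcup}}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\ops}{\mathsf{s}}
\newcommand{\opu}{\mathsf{u}}
\newcommand{\ope}{\mathsf{e}}
\newcommand{\geqs}{\geqslant}
\newcommand{\leqs}{\leqslant}

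\title{Double shuffle without regularisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

Call a tuple $\mb k=(k_1,\ldots,k_p)$ of positive integers \emph{convergent} if $k_1\geqs2$. It then has a multiple zeta value
\[
\zeta(\mb k)=\sum_{n_1>\cdots>n_p>0}n_1^{-k_1}\cdots n_p^{-k_p}.
\]
A product of two such values can be expanded by shuffle or by stuffle, and this gives the convergent (or finite) double shuffle relations. By comparing two regularisations of the divergent values, K.~Ihara, M.~Kaneko and D.~Zagier \cite{IKZ} and G.~Racinet \cite{Rac} arrived at the system of \emph{regularised} double shuffle relations. This system is strictly larger. For instance no product has weight $3$, so Euler's relation $\zeta(2,1)=\zeta(3)$ is not in the ideal of the convergent relations.

In \cite{Sou}, I.~Soud\`eres proves the convergent relations for the framed motives of A.B.~Goncharov and Y.~Manin \cite{GM}. His geometric method does not treat divergent words. The regularised relations are usually obtained from some further input, such as the asymptotics of divergent sums \cite{IKZ,Rac}, Hodge theory \cite{Gon} or the pentagon equation \cite{Fur}. It has also been conjectured that adding the infinite family of Hoffman's relations is enough (see \cite{IKZ}).

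We show here that no further input is needed. \emph{Every solution of the convergent double shuffle relations in a reduced $\Q$-algebra satisfies all the regularised double shuffle relations} (Theorem \ref{main}). In other words, the ideal of the regularised relations is the radical of the ideal of the convergent ones. For example, some power of $\zeta(2,1)-\zeta(3)$ lies in the latter ideal. Soud\`eres' theorem therefore extends to the full regularised system (Corollary \ref{motivic}), and so does its analogue in any other reduced algebra. Reducedness cannot be removed, even if finitely many relations are added (Proposition \ref{sharp}). We obtain no bound for the exponents of nilpotency, and we do not address the conjecture of \cite{IKZ} that the regularised relations generate all relations.

The main tool is a formal version of the multitangent functions of O.~Bouillot \cite{Bou}. Their factorisation, their reduction to monotangents and the vanishing of their residue by shuffle are due to him in the case of the real multiple zeta values. M.~Hirose \cite{Hir} applied them to the parity theorem, and formal multitangent series appear in the work of H.~Kawamura and T.~Maesaka \cite{KM}. The comparison of the two antipodes in Lemma \ref{kernel} is related to M.~Ren's \cite{Ren} for regularised solutions. Without regularisation, the multitangents are at first only known to be elliptic functions. This reflects the fact that multiple Eisenstein series satisfy many of the convergent relations \cite{BT}. In Section \ref{secT} we prove that they are trigonometric. In Section \ref{secmain} we prove that any failure of the regularised relations is obstructed at second order.

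\section{Convergent and regularised double shuffle relations}

\subsection{The convergent relations}
Put $y_k=x^{k-1}y$ and identify a tuple $\mb k$ with the word $y_{k_1}\cdots y_{k_p}$. The weight of a word is its length in $x,y$. Let $\h^1$ be the vector space spanned by all tuples, and $\h^0$ the subspace spanned by the empty tuple and the convergent ones. Both are algebras for the shuffle $\sha$ of words in $x,y$ and for the stuffle $*$ of tuples, and $\h^1=\h^0[y]$ for either product \cite{IKZ}.

\begin{defn}
A \emph{solution} in a commutative $\Q$-algebra $R$ is a linear map $Z:\h^0\to R$ such that $Z(\emptyset)=1$ and
\[
Z(\mb k\sha\mb l)=Z(\mb k)Z(\mb l)=Z(\mb k*\mb l)\qquad(\mb k,\mb l\in\h^0).
\]
We write $\mc Z^{c}$ for the graded $\Q$-algebra generated by symbols $Z(\mb k)$ subject to these relations.
\end{defn}

\subsection{Generating series and regularisation}
Let $V=R\langle\!\langle x,y\rangle\!\rangle$, let $W=R\oplus Vy=R\langle\!\langle y_1,y_2,\ldots\rangle\!\rangle$, and let $\pi:V\to W$ be the projection with kernel $Vx$. The coefficient of a word $\mb k$ in a series $G$ is written $G(\mb k)$. The stuffle is dual to the coproduct
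\[
\Delta_*(y_k)=y_k\otimes1+1\otimes y_k+\sum_{0<i<k}y_i\otimes y_{k-i}.
\]
For elements of $W$, the words ``group-like'' and ``primitive'' refer to $\Delta_*$. The coefficients of $\log(1+\sum y_kt^k)$ are free primitive generators of $W$, the first two being $y$ and $y_2-y^2/2$. Newton's identities give, for a group-like $G\in W$,
\begin{equation}\label{newton}
G|_{x=0}=\exp\Big(\sum_{k\geqs1}\frac{(-1)^{k-1}}{k}G(y_k)\,y^k\Big).
\end{equation}

A solution $Z$ determines two series whose coefficients on $\h^0$ are given by $Z$. The first, $\Phi\in V$, is the exponential of a Lie series without linear term. The second, $\Psi\in W$, is group-like with $\Psi(y)=0$. Put $\Gamma_0=\Psi|_{x=0}\in R[[y]]$.

\begin{defn}[\cite{IKZ,Rac}]
The \emph{regularised double shuffle relations} are the convergent relations together with the coefficients of the identity
\begin{equation}\label{reg}
\Psi=\Gamma_0\,\pi(\Phi).
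\end{equation}
They define a quotient $\mc Z^{reg}$ of $\mc Z^c$.
\end{defn}

\subsection{The series $\Gamma$}
From here until Section \ref{secend}, we fix a solution in an algebraically closed field $R=K$ of characteristic $0$, and all vector spaces are over $K$.

\begin{nota}
Put $z=x-y$ and $w=x-y/2$.
\begin{itemize}
\item $O(k)$ denotes the series having only terms of weight at least $k$, and $J=yV+Vy$.
\item $\partial_x$ and $\partial$ are the derivations of $V$ with $\partial_xx=1$, $\partial_xy=0$ and $\partial w=0$, $\partial y=1$. Both kill the Lie series in $O(2)$.
\item $E=\ker\partial_x$. By Lazard elimination \cite{Reu}, $E$ is the completed free algebra on the $C_k=\ad_w^k(y)$, $k\geqs0$. The Lie series lying in $E$ are the Lie series in the $C_k$, and $V=E\oplus Vx$.
\item $S$ is the anti-automorphism of $V$ with $S(x)=-x$, $S(y)=-y$. Thus $S(\Phi)=\Phi^{-1}$.
\item $v\mapsto\ol v$ is the automorphism of $V$ with $\ol w=-w$, $\ol y=y$. Thus $\ol x=-z$.
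\item $v\mapsto v^-$ is the anti-automorphism of $W$ with $y_k^-=(-1)^ky_k$. It respects $\Delta_*$, and $yv^-=S(v)y$.
\item $\ops(v)=(yv+vy)/2$. This operator is injective on $V$.
\end{itemize}
\end{nota}

The series
\[
h=1+\sum_{k\geqs1}\la^{-k}y_k=1+(\la-x)^{-1}y=(\la-x)^{-1}(\la-z)
\]
is group-like, with inverse $1-(\la-z)^{-1}y$. So the antipode $S_*$ of $W$ sends $x^ky$ to $-z^ky$, and
\begin{equation}\label{antipode}
S_*(v^-)=\ol v\qquad(v\in W).
\end{equation}

The map $\pi:E\to W$ is bijective and commutes with left multiplication by $y$. Let $\wh\Psi\in E$ be the preimage of $\Psi$. As $\Phi\in E$ and $\Psi-\pi(\Phi)\in yW$, we can write
\[
\wh\Psi=\Gamma\Phi,\qquad \Gamma\in1+yE .
\]
We have $\Gamma|_{x=0}=\Gamma_0$ and $\Gamma=1+O(2)$. To prove \eqref{reg} it suffices to show that $\Gamma=\Gamma_0$. We shall use the Lie series
\[
x'=\Phi x\Phi^{-1},\qquad z'=\ol\Phi z\ol\Phi^{-1}.
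\]

\section{Preliminaries on Lie polynomials}

\subsection{First letters and block polynomials}

\begin{lem}\label{lie}
Let $A$ be the free associative algebra on an alphabet containing $y$, and let $L\subset A$ be the free Lie algebra.
\begin{enumerate}
\item $L$ has a complement in $A$ which is stable under $\ad L$.
\item If no word of $\nu\in L$ begins with the letter $a$, then $\nu$ does not involve $a$. In particular $L\cap yA=Ky$.
\item $L\cap(yA+Ay)=Ky+[y,L]$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from the Poincar\'e--Birkhoff--Witt theorem. As $\nu$ vanishes on shuffles, $\nu(uav)=\pm\nu(a(\tilde u\sha v))$, where $\tilde u$ is the reverse of the word $u$. This gives (2). For (3), let $A'$ be the kernel of the derivative with respect to $y$, so that $A=A'\oplus Ay$. Let $\nu\in L\cap(yA+Ay)$ have $\nu(y)=0$. Then $\nu\equiv[y,p]$ modulo $Ay$ for some $p\in A'$. Both sides lie in $A'$, so they are equal, and by (1) we may take $p\in L$.
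\end{proof}

To an element of degree $m$ in $x$ we attach its \emph{block polynomial}, by
\[
y^{k_0}xy^{k_1}x\cdots xy^{k_m}\longmapsto b_0^{k_0}\cdots b_m^{k_m}.
\]
Reduction modulo $yV$ sets $b_0=0$, and reduction modulo $Vy$ sets $b_m=0$. The element $\ad_y^k(x)$ corresponds to $(b_0-b_1)^k$. So for $m\geqs1$ the Lie polynomials correspond to the polynomials $p$ in the differences $\om_i=b_i-b_{i-1}$ which are \emph{alternal}. This means that $p(\alpha\sha\beta)=0$, the sum being over the shuffles of any two non-empty sequences of variables. An alternal $p$ satisfies
\begin{equation}\label{rev}
p(\om_m,\ldots,\om_1)=(-1)^{m-1}p(\om_1,\ldots,\om_m).
\end{equation}
All this applies with $w$ in place of $x$, and then $\partial$ acts as $\sum\partial/\partial b_i$.

\subsection{Three lemmas}
Suppose that $r$ is homogeneous in weight and that $ry$ is primitive. If $\eta$ is the component of $r$ of highest degree in $x$, then $\eta y$ is a Lie polynomial in the letters $y_k$. Indeed, the terms $y_i\otimes y_{k-i}$ of $\Delta_*$ lower the degree in $x$. The first two lemmas concern such elements.

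\begin{lem}\label{odd}
Let $\eta\neq0$ be bihomogeneous, of degree $m\geqs2$ in $x$. Suppose that $\eta y$ is a Lie polynomial in the $y_k$, and that $\eta$ is congruent modulo $yV$ to a Lie polynomial $\nu$. Then some word of $\eta$ begins with $x^2$.
\end{lem}

\begin{proof}
Otherwise $\eta y$ involves only $y_1$ and $y_2$, by Lemma \ref{lie}(2). It is then a Lie polynomial in the $\ad_y^k(y_2)$, so its block polynomial is $b_1\cdots b_m\,p(\om)$ with $p\neq0$ alternal. Hence
\[
\nu=\om_1(\om_1+\om_2)\cdots(\om_1+\cdots+\om_{m-1})\,p .
\]
The factor in front of $p$ is not invariant under reversal, which contradicts \eqref{rev} for $\nu$ and $p$.
\end{proof}

\begin{lem}\label{even}
Let $\eta$ be bihomogeneous, of degree $m\geqs1$ in $x$, with $S(\eta)=\eta$. Suppose that $\eta y$ is a Lie polynomial in the $y_k$, and that $\eta y\eta$ is congruent modulo $J$ to a Lie polynomial. Then $\eta=0$.
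\end{lem}

\begin{proof}
Assume $\eta\neq0$. Let $v(\om)$ and $v^*(\om)$ be the restrictions of its block polynomial to $b_0=0$ and to $b_m=0$. Then $v\neq0$ by Lemma \ref{lie}(2), and $v^*$ is the reverse of $v$ up to sign. Write $|\alpha|$ for the sum of a sequence $\alpha$. By hypothesis,
\[
v(\om_1,\ldots,\om_m)\,(\om_1+\cdots+\om_m)\,v^*(\om_{m+1},\ldots,\om_{2m})
\]
is alternal on the hyperplane $\om_1+\cdots+\om_{2m}=0$.

We prove by induction on $k<m$ that $v$ and $v^*$ vanish on the shuffles having a factor of length $k\geqs1$. Shuffle $\alpha$ with the concatenation $(\beta,\delta,\beta')$, where $\alpha,\delta$ have length $k$ and $\beta,\beta'$ have length $m-k$. The terms in which $\alpha$ is divided between $v$ and $v^*$ sum to zero by induction. We are left with
\[
v(\alpha\sha\beta)\,(|\alpha|+|\beta|)\,v^*(\delta,\beta')+v(\beta,\delta)\,(|\beta|+|\delta|)\,v^*(\alpha\sha\beta')=0 .
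\]
Restrict to the subspace $|\alpha|+|\beta|=|\delta|+|\beta'|=0$. It projects onto the space of the $(\beta,\delta)$ and onto the space of the $(\alpha,\beta')$. Hence $v^*(\alpha\sha\beta')=0$, and the same holds for $v$ by reversal.

So $v$ is alternal, that is $\eta\equiv\nu$ modulo $yV$ for a Lie polynomial $\nu$. Applying $S$ gives $\eta\equiv-\nu$ modulo $Vy$, so $\eta$ and $\nu$ lie in $J$. Lemma \ref{lie}(3), for the alphabets $\{x,y\}$ and $\{y_k\}$, gives $\nu=[\nu_1,y]$ and $\eta=[\eta_1,y]$, where $\nu_1$ is a Lie polynomial and $\eta_1y$ is a Lie polynomial in the $y_k$. We still have $\eta_1\neq0$, $S(\eta_1)=\eta_1$ and $\eta_1\equiv\nu_1$ modulo $yV$. This step can be repeated indefinitely and lowers the degree in $y$, which is absurd.
\end{proof}

\begin{lem}\label{linear}
Let $\Lambda$ be a Lie polynomial, and let $G\in E$ and $\kappa\in yEy$ be polynomials with
\[
\Lambda+[w,G]=[y,\kappa].
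\]
Then $\kappa$ has no component of even degree $m\geqs2$ in $w$.
\end{lem}

\begin{proof}
We may assume that everything is bihomogeneous in $w,y$, and that $\kappa$ has even degree $m\geqs2$ in $w$ and degree $d\geqs3$ in $y$. After adding a Lie polynomial to $G$, we may also assume that $\Lambda\in[y,V]$.

We first show that $\partial G\in yEy$. Let $D_k$ be the derivation of $E$ with $D_kC_j=\delta_{jk}$, so that $D_0=\partial$, and put $D(t)=\sum t^kD_k$. Then $D(t)\ad_w=(\ad_w+t)D(t)$ and $D(t)\Lambda=0$. Therefore
\begin{equation}\label{Dt}
(\ad_w+t)D(t)G=\sum_kt^kX_k,\qquad X_k=[y,D_k\kappa],
\end{equation}
and so $\sum_k(-\ad_w)^kX_k=0$. Here $X_0\in yE+Ey$, and $X_k\in yEy$ for $k\geqs1$. Identify $C_{k_1}\cdots C_{k_d}$ with $u_1^{k_1}\cdots u_d^{k_d}$, so that $\ad_w$ is multiplication by $u_1+\cdots+u_d$. Differentiation in $u_1$ and $u_d$ gives
\[
\sum_{k\geqs2}k(k-1)(-u_1-\cdots-u_d)^{k-2}X_k=0 .
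\]
These $X_k$ do not depend on $u_1$, so they vanish. By \eqref{Dt}, $D(t)G$ is then independent of $t$ and equal to $X_1$. Thus $\partial G=X_1\in yEy$.

In block polynomials the hypothesis reads
\[
\Lambda(b_0,\ldots,b_m)+G(b_1,\ldots,b_m)-G(b_0,\ldots,b_{m-1})=(b_0-b_m)\kappa ,
\]
with $\kappa$ divisible by $b_0b_m$. Setting $b_0=b_m$ shows that $G$ is invariant under cyclic permutations. Put $H(c;b_1,\ldots,b_m)=G(b_1-c,\ldots,b_m-c)$. As $\Lambda$ is invariant under translations, we have
\[
-\Lambda=H(c;b_1,\ldots,b_m)-H(c;b_0,\ldots,b_{m-1})
\]
both for $c=b_0$ and for $c=b_m$. Comparing the two expressions, we see that the coefficients of $H$ satisfy
\[
H_{k_0;k_1,\ldots,k_m}=-H_{k_m;k_0,\ldots,k_{m-1}}\qquad\text{if all }k_i\geqs1 .
\]
Since $m+1$ is odd, these coefficients vanish. Taking $k_0=1$, we find that no monomial of $\partial G$ is divisible by $b_1\cdots b_m$. But $\partial G$ is cyclically invariant and divisible by $b_1$, so $\partial G=0$. Applying $\partial$ to the hypothesis now gives $\partial\kappa=0$. Thus $\kappa$ is translation invariant and divisible by $b_0$, hence zero.
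\end{proof}

\section{Multitangent series and elliptic functions}\label{secT}

\subsection{The series $T$ and its coefficients}
For $v\in V$ put $v_\la=v(x-\la,y)\in V[[\la]]$. This substitution fixes $E$. It respects $\Delta_*$, because $\partial_xy_k=(k-1)y_{k-1}$ defines a coderivation.

\begin{defn}
The \emph{multitangent series} of $Z$ is $T=\Psi_\la\,h\,(\Psi^-)_\la$. It is group-like, with coefficients in $K(\!(\la)\!)$. We put $T_k=T(y_k)$ and $\xi=T_1$.
\end{defn}

The pole of $T(\mb k)$ has order at most $\max k_i$, and $T_k\in\la^{-k}+K[[\la]]$. The definition also gives
\begin{equation}\label{sym}
\frac{dT}{d\la}=-\partial_xT,\qquad T^-=T|_{\la\mapsto-\la}.
\end{equation}
In particular $T_k'=-kT_{k+1}$ and $\xi$ is odd.

\begin{lem}\label{kernel}
We have
\begin{equation}\label{polar}
T=T^{reg}+\Gamma(\la-x')^{-1}S(\Gamma)y,\qquad T^{reg}\in V[[\la]].
\end{equation}
Write $\Gamma^{-1}T^{reg}\,\ol\Gamma=\sum M_k\la^k$, and put $M=\sum M_kz'^k$ and $\opu(v)=vz'-x'v$. Then
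\begin{equation}\label{ker}
\opu(M)+S(\Gamma)y\ol\Gamma=0 .
\end{equation}
\end{lem}

\begin{proof}
We have $T=\Psi_\la(\Psi^-)_\la+\Psi_\la(\la-x)^{-1}S(\Psi)_\la\,y$. Moreover
\[
\Psi_\la\in\Gamma\Phi+V[[\la]](\la-x),\qquad S(\Psi)_\la\in\Phi^{-1}S(\Gamma)+(\la-x)V[[\la]].
\]
This gives \eqref{polar}. By \eqref{antipode}, $\ol\Psi$ is the inverse of $\Psi^-$, so
\[
(\la-x)\wh\Psi^{-1}T\cdot(\ol\Psi)_\la=(\la-x)\wh\Psi^{-1}\Psi_\la(\la-x)^{-1}\cdot(\la-z).
\]
On each side the factor before the dot lies in $V[[\la]]$, and $(\ol\Psi)_\la\in\ol\Gamma\,\ol\Phi+V[[\la]](\la-z)$. Multiplying by $\Phi$ on the left and by $\ol\Phi^{-1}$ on the right, we get
\[
(\la-x')\Gamma^{-1}T^{reg}\,\ol\Gamma+S(\Gamma)y\ol\Gamma\in V[[\la]](\la-z').
\]
The map $v\la^k\mapsto vz'^k$ kills $V[[\la]](\la-z')$, and it turns this into \eqref{ker}.
\end{proof}

Let $D_L$ and $D_R$ be the operators on $\h^1$ which delete a first, respectively last, entry equal to $1$, and kill the other tuples. They are the transposes of the multiplications by the primitive element $y$, so they are commuting derivations for $*$. Their common kernel is $\h^{00}=K\oplus\h^{00}_+$, where $\h^{00}_+$ is spanned by the non-empty tuples with $k_1,k_p\geqs2$. We consider the algebra $B=T(\h^{00})\subset K(\!(\la)\!)$ and its ideal $I=T(\h^{00}_+)$.

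\begin{lem}\label{B}
The elements of $B$ have residue zero, and $1,T_2,T_3,\ldots$ is a basis of $B$. Either $I=B$, or $I$ is spanned by the $T_k$ with $k\geqs2$.
\end{lem}

\begin{proof}
The residue of $T$ is $\Gamma S(\Gamma)y\in y+Jy$, which vanishes on $\h^{00}$. If $f\in B$ had a zero of exact order $j\geqs1$, then $fT_{j+1}$ would have a non-zero residue. So $B\cap\la K[[\la]]=0$, which gives the basis. Finally $I$ contains every $T_k$ with $k\geqs2$.
\end{proof}

Write $\xi=\la^{-1}+a\la-p\la^3-q\la^5+\cdots$ and $\wp=T_2+a=a-\xi'$. As $B\cap\la K[[\la]]=0$, we have the Weierstrass equations
\begin{equation}\label{weier}
\wp''=6\wp^2-30p,\qquad\wp'^2=4\wp^3-60p\wp-140q .
\end{equation}
Thus $\wp=\la^{-2}+3p\la^2+5q\la^4+3p^2\la^6+\cdots$, and $\xi$ is determined by $a,p,q$.

\subsection{The Kronecker function}
Let $\vt=\la+\cdots$ be the odd series with $\vt'/\vt=\xi$, and put
\[
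F(\la,s)=\frac{\vt(\la+s)}{\vt(\la)\vt(s)}=\frac1\la+\frac1s+\sum_{i,j\geqs0}f_{ij}\la^is^j=\frac1s+\xi(\la)+A_1(\la)s+A_2(\la)s^2+\cdots.
\]
Taylor's formula for $\log\vt$ gives
\begin{equation}\label{FB}
sF(\la,s)\in e^{s\xi}B[[s]],\qquad 2A_1=\xi^2-\wp,\qquad 6A_2=\xi^3-3\xi\wp-\wp'.
\end{equation}
Since $F$ is symmetric, $\prod u_iF(u_i,\la)$ has its coefficients in $B$ when $\sum u_i=0$. Hence
\begin{equation}\label{fay}
\operatorname*{Res}_{s=0}\ F(u_0,s)\cdots F(u_r,s)=0\qquad\text{if }u_0+\cdots+u_r=0 .
\end{equation}

\begin{lem}\label{kron}
If $I=B$, there is $T_c\in W\cap E$ such that $\ops(T_c)=\Gamma S(\Gamma)y$ and
\[
T^{reg}=T_c+\sum_{i,j}f_{ij}\,\ops^j\big(\Gamma(\la-x')^iS(\Gamma)y\big).
\]
\end{lem}

\begin{proof}
Choose $\mb e\in\h^{00}_+$ with $T(\mb e)=1$. Let $(1,\mb e)$ and $(\mb e,1)$ denote concatenations, and put
\[
\vp_L=T(1,\mb e),\qquad\vp_R=T(\mb e,1),\qquad T^\circ=e^{-\vp_Ly}\,T\,e^{-\vp_Ry}.
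\]
For large $N$, the coefficient $T^\circ(\mb k)$ is the value of $T$ on
\[
\sum_{i,j}\frac{(-1)^{i+j}}{i!\,j!}\,D_L^iD_R^j\mb k*(1,\mb e)^{*i}*(\mb e,1)^{*j}*\mb e^{*(N-i-j)} .
\]
This element is killed by $D_L$ and $D_R$, so $T^\circ$ has its coefficients in $B$.

Let $\mb e'\in\h^{00}_+$ be the image of $\mb e$ under the transpose of $\partial_x$. By \eqref{sym} we have $T(\mb e')=0$, and so
\[
-\vp_R'=T(\mb e',1)+T(\mb e,2)=T^\circ(\mb e',1)+T(\mb e,2)\in B .
\]
Thus $\vp_R\in B+K\xi+K\la$, and likewise for $\vp_L$. Changing $\vp_L$ and $\vp_R$ by elements of $B$, we may assume that they are odd, and $T^\circ$ still has its coefficients in $B$. The symmetry in \eqref{sym} shows that the same is true of $e^{-\vp_Ry}Te^{-\vp_Ly}$. The coefficients of $(\mb e,1)$ and of $y$ now give $\vp_L\equiv\vp_R$ and $\vp_L+\vp_R\equiv\xi$ modulo $B$. Hence $e^{-\xi\ops}T$ has its coefficients in $B$.

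Consider the difference
\[
X=\ops(T)-\sum_{k\geqs0}\frac{(-1)^k}{k!}\,\frac{\partial^k(sF)}{\partial\la^k}(\la,\ops)\big(\Gamma x'^kS(\Gamma)y\big).
\]
It has no pole, by \eqref{polar}. The space $e^{s\xi}B[[s]]$ is stable under $d/d\la$, so \eqref{FB} shows that $Y=e^{-\xi\ops}X$ has its coefficients in $B$. Suppose $Y\neq0$, and let $Y_n$ be its part of lowest weight. It has no pole, so it is independent of $\la$. The part $Y_{n+1}+\xi\,\ops(Y_n)$ of $X$ then has residue $\ops(Y_n)\neq0$, a contradiction. So $X=0$, which says that
\[
\ops\Big(T^{reg}-\sum f_{ij}\,\ops^j\big(\Gamma(\la-x')^iS(\Gamma)y\big)\Big)=\Gamma S(\Gamma)y .
\]
The lemma follows, as $\ops$ is injective and commutes with $d/d\la$ and $\partial_x$.
\end{proof}

\subsection{The multitangents are trigonometric}

\begin{prop}\label{trig}
There is $\mu\in K$ such that
\[
\xi=\frac\mu2\coth\frac{\mu\la}2,\qquad\vt=\frac2\mu\sinh\frac{\mu\la}2 .
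\]
For $\mu=0$ this means $\xi=1/\la$ and $\vt=\la$.
\end{prop}

\begin{proof}
It is enough to prove that
\begin{equation}\label{apq}
a^2=5p,\qquad a^3-15ap-35q=0,
\end{equation}
for then $a,p,q$ are those of the hyperbolic cotangent with $\mu^2=12a$. If $I\neq B$, we obtain \eqref{apq} by reducing \eqref{weier} modulo $I$.

Suppose that $I=B$. By Lemma \ref{kron},
\[
M=\Gamma^{-1}T_c\ol\Gamma+\sum_{i,j,l}\frac{f_{ij}}{2^j}\binom jl\,\Gamma^{-1}y^l\Gamma\;\opu^i\big(S(\Gamma)y^{1+j-l}\,\ol\Gamma\big).
\]
We read \eqref{ker} in the commutative quotient $K[[C_0,C_1,\ldots]]$ of $E$. There $T_c=\Gamma S(\Gamma)$ and $\opu=-d-\ell$, where $d$ is the derivation induced by $\ad_w$ and $\ell$ is the image of $x'-z'$. Since $x'-z'$ is a Lie series, $\ell$ is \emph{linear} in the $C_k$.

Identify $C_{k_1}\cdots C_{k_r}$ with $\sum_{\sigma\in\mathfrak S_r}u_{\sigma(1)}^{k_1}\cdots u_{\sigma(r)}^{k_r}$, and allow quotients of symmetric power series in each degree $r$. The product of two elements is then obtained by summing over all distributions of the variables between them, and $d$ is multiplication by $u_1+\cdots+u_r$. Put
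\[
N=\exp(d^{-1}\ell)\,S(\Gamma)\ol\Gamma=1+N_1+N_2+\cdots.
\]
Write $\equiv$ for equality in degree $3$ up to sums of functions of two of the variables. Multiples of $y$ are such sums. As $S(\Gamma)\ol\Gamma-1$ is a multiple of $y$ without linear term,
\begin{equation}\label{N3}
N_3\equiv N_1(u_1)N_1(u_2)N_1(u_3).
\end{equation}
Multiply \eqref{ker} by $\exp(d^{-1}\ell)$ and divide by $d$. In positive degrees we obtain
\[
N=\xi(d)(yN)-\tfrac12\big(A_1(d)(y^2N)+yA_1(d)(yN)\big)+\tfrac14A_2(d)(y^3N)+\cdots,
\]
where the omitted terms are multiples of $y$ of degree $3$, or have degree at least $4$. Put $\xi_i=\xi(u_i)$. In degree $1$ we get $N_1=\xi$. In degree $2$, using \eqref{fay} with $r=2$,
\begin{align*}
N_2&=\xi(d)(\xi_1+\xi_2)-A_1(d)-\tfrac12\big(A_1(u_1)+A_1(u_2)\big)\\
&=\xi_1\xi_2+\tfrac12\big(A_1(u_1)+A_1(u_2)\big).
\end{align*}
In degree $3$, using \eqref{fay} with $r=3$,
\begin{align*}
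N_3&\equiv\xi(d)\Big(\sum_{i<j}\xi_i\xi_j+\sum_iA_1(u_i)\Big)-A_1(d)\sum_i\xi_i+\tfrac32A_2(d)\\
&\equiv\xi_1\xi_2\xi_3+\tfrac12A_2(u_1+u_2+u_3).
\end{align*}
Compare with \eqref{N3} and differentiate in $u_1,u_2,u_3$. This gives $A_2'''=0$. By \eqref{FB}, the coefficients of $\la^3$ and $\la^5$ in $6A_2$ are
\[
a^3-15ap-35q\qquad\text{and}\qquad-15p^2-21aq-3a^2p .
\]
Both vanish, and elimination of $q$ gives $(a^2-5p)^2=0$. This proves \eqref{apq}.
\end{proof}

\subsection{Reduction to monotangents}
We now have $T_2=-\xi'=\xi^2-\mu^2/4$, and the $T_k$ with $k\geqs2$ span $T_2K[\xi]$. Over any extension of $K$, an exponential $e^{\alpha\la}$ is a rational function of $\xi$ if and only if $\alpha\in\mu\Z$.

\begin{lem}\label{degen}
If $I\neq B$, then $T$ has its coefficients in $K[\xi]$, and its values at $\xi=\pm\mu/2$ are $e^{\pm\mu y/2}$.
\end{lem}

\begin{proof}
For $\mb k\in\h^{00}_+$ put
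\[
L_{\mb k}(s)=\sum_{j\geqs0}T(\mb k,\{1\}^j)\,s^j\in K[[s]](\!(\la)\!).
\]
The series $\sum(\mb k,\{1\}^j)s^j$ is killed by $D_L$, and $D_R$ multiplies it by $s$. So a product $\prod L_{\mb k_i}(s_i)$ with $\sum s_i=0$ has its coefficients in $I$. Its pole order is bounded, so it is a polynomial in $\xi$ which vanishes at $\pm\mu/2$.

Let $\KK=K(\!(s)\!)$, and let $\mc L\subset\KK(\!(\la)\!)$ be the $\KK[\xi]$-module generated by the $L_{\mb k}$. Multiplication by $L_{(2)}(-s)$ identifies $\mc L$ with an ideal of $\KK[\xi]$, so $\mc L$ has a generator $L$. By \eqref{sym},
\[
-\frac{dL_{\mb k}}{d\la}=L_{\mb k'}+\sum_{i\geqs0}s^{i+1}L_{(\mb k,\{1\}^i,2)},
\]
where $\mb k'$ is the image of $\mb k$ under the transpose of $\partial_x$. After multiplication by $L_{(2)}(-s)$, the sum converges $s$-adically in a finite-dimensional subspace of that ideal. Hence $\mc L$ is stable under $d/d\la$, and $L'/L\in\KK[\xi]$. A logarithmic derivative has at most a simple pole, with integer residue. So $L$ is a constant multiple of $(\xi-\mu/2)^je^{\alpha(s)\la}$, with $j\in\Z$ and $\alpha\in\KK$.

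The products of two and of three factors $L_{(2)}$ show that $\alpha(s)+\alpha(-s)$ and $\alpha(s_1)+\alpha(s_2)+\alpha(-s_1-s_2)$ lie in $\mu\Z$. Differentiating the second expression, we see that $\alpha=\beta s+\alpha_0$ with $\beta,\alpha_0\in K$. Both $2\alpha_0$ and $3\alpha_0$ lie in $\mu\Z$, hence so does $\alpha_0$. Thus
\[
R_{\mb k}(s)=e^{-\beta s\la}L_{\mb k}(s)\in\KK[\xi,1/T_2].
\]
The product $R_{\mb k}(s)R_{\mb k}(-s)$ vanishes at $\xi=\pm\mu/2$, and its two factors have the same order there. So $R_{\mb k}$ is a polynomial in $\xi$ vanishing at $\pm\mu/2$. Its coefficients lie in $K[[s]]$, since those of its expansion in $\la$ do.

As $\h^1=\h^0[y]$, the group-like series $e^{\beta\la y}Te^{-\beta\la y}$ has all its coefficients in $K[\xi]$. By the symmetry in \eqref{sym}, so does $e^{-\beta\la y}Te^{\beta\la y}$. Both series $e^{\pm\beta s\la}L_{(2)}(s)$ are therefore polynomials in $\xi$, which forces $\beta=0$. Finally, the values of $T$ at $\xi=\pm\mu/2$ are group-like, vanish on the convergent tuples, and take the values $\pm\mu/2$ on $y$. So they are $e^{\pm\mu y/2}$.
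\end{proof}

\begin{prop}\label{red}
There is a group-like $U\in W\cap E$ with $U^-=U$ such that
\[
T=\vt'(\ops)U+\Gamma\,\xi(\la-x')\,S(\Gamma)y,\qquad\Gamma S(\Gamma)y=\vt(\ops)U .
\]
\end{prop}

\begin{proof}
Suppose first that $I=B$. By Proposition \ref{trig} we have $F(\la,s)=\xi(\la)+\xi(s)$. So both formulas follow from Lemma \ref{kron}, with $U=(\ops/\vt(\ops))T_c$. They show that $T$ has its coefficients in $K[\xi]$, and that its values at $\xi=\pm\mu/2$ are
\[
\Big(\vt'(\ops)\pm\frac\mu2\vt(\ops)\Big)U=e^{\pm\mu y/4}\,U\,e^{\pm\mu y/4}.
\]
Hence $U$ is group-like, and \eqref{sym} gives $U^-=U$.

If $I\neq B$ we take $U=1$. By Lemma \ref{degen} and \eqref{polar}, the series $T-\Gamma\xi(\la-x')S(\Gamma)y$ has its coefficients in $K[\xi]$ and has no pole. So it is a constant $C$, and
\[
C\pm\frac\mu2\,\Gamma S(\Gamma)y=e^{\pm\mu y/2}.
\]
This finishes the proof when $\mu\neq0$.

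When $\mu=0$ we have $T^{reg}=1$, and we must show that $r=\Gamma S(\Gamma)-1$ vanishes. Clearly $S(r)=r$. Since $T=1+(1+r)y\la^{-1}+\cdots$ is group-like, $ry$ is primitive, and \eqref{antipode} gives $\ol r=r$. Now $\Gamma\equiv1+r\equiv\ol\Gamma$ modulo $Vy$, and $S(\Gamma)\equiv1+r$ modulo $yV$. Hence $M=\Gamma^{-1}\ol\Gamma$ is congruent to $1$ modulo $Vy$ as well as modulo $yV$, and \eqref{ker} becomes
\[
ryr\equiv x'-z'\pmod J .
\]
Suppose $r\neq0$, and let $\eta$ be the component of highest degree in $x$ of its part of lowest weight. Then $\eta y$ is a Lie polynomial in the $y_k$ of weight at least $2$, so $\eta$ involves $x$. As $x'-z'$ is a Lie series, $\eta$ contradicts Lemma \ref{even}.
\end{proof}

\section{The regularised relations}\label{secmain}

\subsection{An equation for $\Gamma$}
In what follows, a quotient by $\mu$ is computed by treating the explicit occurrences of $\mu$ as an indeterminate, so that it makes sense for $\mu=0$.

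By Proposition \ref{red}, equation \eqref{ker} reads
\[
\opu\big(\Gamma^{-1}\,\vt'(\ops)U\,\ol\Gamma\big)+\opu\,\xi(\opu)\big(\Gamma^{-1}\,\vt(\ops)U\,\ol\Gamma\big)=0 .
\]
Apply the operator $\vt(\opu)/\opu$, then multiply by $e^{\mu x'/2}$ on the left and by $e^{\mu z'/2}$ on the right. We get
\begin{equation}\label{XZ}
\frac1\mu\big(M_+e^{\mu z'}-e^{\mu x'}M_-\big)=0,\qquad M_\pm=\Gamma^{-1}e^{\pm\mu y/4}Ue^{\pm\mu y/4}\,\ol\Gamma .
\end{equation}
Define $\gamma\in yE$, $\tau\in E$ and $w_1,w_2\in V$ by
\begin{gather*}
\Gamma=\Gamma_0(1+\gamma),\qquad\Gamma_0^{-1}U\Gamma_0=1+\tau\vt(y),\\
w_1=\frac{e^{-\mu y/4}e^{\mu x'}e^{-\mu y/4}-1}\mu,\qquad w_2=\frac{e^{\mu y/4}e^{\mu z'}e^{\mu y/4}-1}\mu .
\end{gather*}
Note that $\gamma$ has no component of degree $0$ in $w$. With $\ope=\exp(\mu\ad_y/4)$, put
\[
m_\pm=(1+\ope^{\mp1}\gamma)^{-1}\,(1+\tau\vt(y))\,(1+\ope^{\pm1}\ol\gamma),\qquad\Lambda=w_1-w_2 .
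\]
Then $m_\pm=e^{\mp\mu y/4}M_\pm e^{\mp\mu y/4}$, and \eqref{XZ} becomes
\begin{equation}\label{master}
\Lambda m_-+w_2m_--m_+w_2=\frac{m_+-m_-}\mu .
\end{equation}
We can write $w_i=(e^{\mu l_i}-1)/\mu$ with Lie series $l_i=w+O(2)$. So $\partial w_i=0$, and the part of lowest weight of $\Lambda$ is a Lie polynomial.

Two further relations link $\gamma$ and $\tau$. From $\partial_xU=0$ and $U^-=U$ we get $U(y_k)=0$ for all $k$, so $U|_{x=0}=1$ by \eqref{newton}. Setting $x=0$ in Proposition \ref{red} gives $\Gamma_0S(\Gamma_0)y=\vt(y)$. The same proposition then gives $(1+\gamma)(1+S\gamma)=1+\vt(\ops)\tau$. Also $\ol U=U^{-1}$ by \eqref{antipode}. Therefore
\begin{equation}\label{gt}
\gamma\equiv\vt(y/2)\,\tau\pmod{yVy},\qquad\tau+\ol\tau=-\tau\vt(y)\ol\tau .
\end{equation}

\subsection{The first order}
Assume that $\gamma\neq0$, and let $g$ be its part of lowest weight $n\geqs2$. Since $\ops$ is injective, $\tau=O(n-1)$. Let $t$ be the part of $\tau$ of weight $n-1$. Then $U=1+ty+O(n+1)$, so $ty$ is primitive and $S(t)=-t$. By \eqref{gt},
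\begin{equation}\label{tbar}
\ol t=-t,\qquad\tau+\ol\tau=tyt+O(2n).
\end{equation}

\begin{lem}\label{first}
We have $\ol g=-g$, and $G=ty-2g$ is equal to $[t^\circ,y]$ for a Lie polynomial $t^\circ$ with $t\equiv t^\circ$ modulo $yV$. Moreover $t\neq0$ and $n\geqs3$.
\end{lem}

\begin{proof}
Equation \eqref{master} shows that $\Lambda=O(n+1)$. Its part of weight $n+1$ is
\[
\Lambda_{n+1}+[w,\,ty-g+\ol g]=\tfrac12[y,\,g+\ol g],
\]
and $\Lambda_{n+1}$ is a Lie polynomial. By \eqref{gt} and \eqref{tbar}, $g+\ol g$ lies in $E\cap yVy=yEy$. It is even in $w$ and has no component of degree $0$. So it vanishes, by Lemma \ref{linear}.

Thus $[w,G]$ is a Lie polynomial. By Lemma \ref{lie}(1), $G$ is a Lie polynomial plus a multiple of $w^n$, and this multiple is zero because $G\in J$. Lemma \ref{lie}(3) gives $G=[t^\circ,y]$, and $t\equiv t^\circ$ because $g\in yV$. If $t$ were zero, $G=-2g$ would be a non-zero Lie polynomial of weight $n$ in $yV$, against Lemma \ref{lie}(2). Finally $t\in E$ is odd in $w$, so its weight is at least $2$.
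\end{proof}

\subsection{The second order}
Put $P=ty$. Expanding $m_\pm$, and using $\ol g=-g$ and $G=P-2g$, we find
\begin{equation}\label{m2}
m_\pm=1+\tau\vt(y)-\ope^{\mp1}\gamma+\ope^{\pm1}\ol\gamma+\tfrac12(G^2-P^2)+O(2n+1).
\end{equation}
The terms of $(m_+-m_-)/\mu$ which are linear in $\gamma,\ol\gamma,\tau$ add up to $\vt(\ad_y/2)(\gamma+\ol\gamma)$. Modulo $O(2n+2)$, the other terms add up to
\[
\tfrac12\big([y,g](P-g)-(P-g)[y,g]-[y,g^2]\big)=\tfrac14[y,P]P-\tfrac14[y,G]G-\tfrac12[y,Pg].
\]
So \eqref{master} gives
\begin{equation}\label{second}
\tfrac14[y,t]yty+\vt(\ad_y/2)(\gamma+\ol\gamma-tyg)=\Lambda'+w_2m_--m_+w_2+O(2n+2),
\end{equation}
where $\Lambda'=\Lambda+\Lambda_{n+1}G+\frac14[y,G]G$ is killed by $\partial$.

The automorphism of $V$ which fixes $y$ and sends $w$ to $w_2$ commutes with $\partial$, and it does not change the part of lowest weight of any series. We shall use its inverse to replace $w_2$ by $w$.

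\begin{lem}\label{shape}
We have $t=c\,\ad_y^k(w)$ with $c\neq0$ and $k=n-2\geqs1$, and $g=yt/2$.
\end{lem}

\begin{proof}
We compute modulo $J$, which contains $[y,V]$ and $\partial(yVy)$. By \eqref{gt} we have $\partial\gamma\equiv\tau/2$ and $\partial\ol\gamma\equiv\ol\tau/2$. As $\partial$ commutes with $\ad_y$, equations \eqref{m2} and \eqref{tbar} give
\[
\partial m_\pm\equiv\tau-\tfrac12\tau+\tfrac12\ol\tau-\tfrac12tyt\equiv0\pmod{J+O(2n)}.
\]
The image under $\partial$ of the left-hand side of \eqref{second} is congruent to $-\frac14ty^2t$. Hence $ty^2t\in J+w_2J+Jw_2+O(2n+1)$. Since $ty^2t$ has weight $2n$, it follows that
\[
ty^2t\in J+wJ+Jw .
\]
So no word of $ty^2t$ in the letters $w,y$ both begins and ends with $w^2$. As $S(t)=-t$, no word of $t$ begins with $w^2$.

The component of $t$ of highest degree in $x$ is obtained from its component of highest degree in $w$ by writing $x$ for $w$. By Lemmas \ref{first} and \ref{odd}, this degree is at most $1$. As $t$ is odd in $w$, it has degree exactly $1$, and so $t^\circ=c\,\ad_y^k(w)$. Then $t^\circ y=c\,\ad_y^k(y_2-y^2/2)$ is primitive. So $(t-t^\circ)y$ is a primitive element of $yW$ of weight $n$, and it vanishes by Lemma \ref{lie}(2). Thus $t=t^\circ$, and $2g=ty-[t,y]=yt$.
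\end{proof}

\begin{prop}\label{gamma}
We have $\Gamma=\Gamma_0$.
\end{prop}

\begin{proof}
We continue to assume that $\gamma\neq0$. By \eqref{gt}, \eqref{tbar} and Lemma \ref{shape},
\[
\gamma+\ol\gamma-tyg\in\tfrac12[y,t]yt+yVy+O(2n+1).
\]
So the left-hand side of \eqref{second} is $\frac14y[y,t]yt$ modulo $[y,yVy]+O(2n+2)$. Replacing $w_2$ by $w$ as before, we get
\[
y[y,t]yt\in\ker\partial+[y,yVy]+wV+Vw .
\]
Take the component of degree $2$ in $w$. To a block polynomial $\Omega(b_0,b_1,b_2)$ attach
\[
\Omega^\sharp(u,v)=\Omega(u,v,u)-\Omega(u,v,0)-\Omega(0,v,u)+\Omega(0,v,0).
\]
This vanishes on $[y,yVy]+wV+Vw$. If $\Omega$ is translation invariant, then $\Omega^\sharp(u,v)=\Omega^\sharp(-u,v-u)$. So the block polynomial
\[
\Omega=c^2\,b_0b_1(b_0-b_1)^{k+1}(b_1-b_2)^k
\]
of $y[y,t]yt$ must have this symmetry. But
\[
\Omega^\sharp(u,v)-\Omega^\sharp(-u,v-u)=(-1)^kc^2\,uv(u-v)\big((v-u)^k-v^k\big)^2,
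\]
which is non-zero because $k\geqs1$. This contradiction shows that $\gamma=0$.
\end{proof}

\subsection{Regularised double shuffle}\label{secend}

\begin{thm}\label{main}
Every solution of the convergent double shuffle relations in a reduced commutative $\Q$-algebra satisfies the regularised double shuffle relations. The kernel $\mathfrak n$ of $\mc Z^c\to\mc Z^{reg}$ is the nilradical of $\mc Z^c$.
\end{thm}

\begin{proof}
Over an algebraically closed field, Proposition \ref{gamma} gives $\wh\Psi=\Gamma_0\Phi$, and applying $\pi$ gives \eqref{reg}. A reduced algebra embeds in a product of such fields, which proves the first assertion. It follows that $\mathfrak n$ lies in every prime ideal of $\mc Z^c$. The opposite inclusion holds because $\mc Z^{reg}$ is a polynomial algebra over $\Q$, by the theorem of \'Ecalle and Racinet (\cite{Rac}; see also \cite{BCK}).
\end{proof}

The next proposition shows that the passage to the radical cannot be avoided.

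\begin{prop}\label{sharp}
No local ring of $\mc Z^c$ is reduced. Every set of homogeneous generators of $\mathfrak n$ contains an element of each weight at least $3$. In particular $\mathfrak n$ is not finitely generated.
\end{prop}

\begin{proof}
Let $Z$ be a solution in a field $K$, let $k\geqs2$, and write $y^{k-1}\Gamma_0^{-1}=\sum c_jy^j$. Over $K[\ve]/(\ve^2)$ put
\[
\Phi_\ve=\big(1+\ve(-\ad_y)^kx\big)\Phi,\qquad\Psi_\ve=\Big(1+\ve\sum_jc_j(-\ad_y)^j(y_2-y^2/2)\Big)\Psi .
\]
These series are multiplicative for $\sha$ and for $*$ respectively. By \eqref{reg}, both $\pi(\Phi_\ve)$ and $\Psi_\ve$ are congruent to $(1+\ve xy^k)\pi(\Phi)$ modulo $yW$. So they come from a solution $Z_\ve$, which has the same $\Gamma_0$ as $Z$. The coefficient of $yxy^{k-1}$ in $\Psi_\ve-\Gamma_0\pi(\Phi_\ve)$ is $-(k-1)\ve+k\ve=\ve$. Thus $Z_\ve$ is non-zero on an element of $\mathfrak n$ of weight $k+1$, and this element survives in the local ring at $Z$.

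Now take the solution with $\Phi=\Psi=1$. Then $Z_\ve$ kills every homogeneous element of positive weight other than $k+1$. So such elements cannot generate $\mathfrak n$.
\end{proof}

We return to the motivic setting. For a convergent tuple $\mb k$, let $\zeta^{\mc M}(\mb k)$ be the framed motive of \cite{GM}. It is an element of the commutative Hopf algebra $\mc A_\bullet$ of framed mixed Tate motives over $\Q$. The regularised relations for motivic multiple zeta values can also be reached through the fundamental group \cite{Gon,Fur}. Here they follow from the geometry of convergent integrals alone.

\begin{coro}\label{motivic}
The framed motives $\zeta^{\mc M}(\mb k)$ satisfy all the regularised double shuffle relations.
\end{coro}

\begin{proof}
The main result of \cite{Sou} says that $\zeta^{\mc M}:\h^0\to\mc A_\bullet$ is multiplicative for $\sha$ and for $*$. A commutative Hopf algebra over $\Q$ is reduced, by Cartier's theorem. So Theorem \ref{main} applies.
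\end{proof}

\begin{thebibliography}{BCK24}

\bibitem[BCK24]{BCK}
A.~Burmester, N.~Confurius, and U.~K\"uhn, \emph{AGZT-Lectures on formal multiple zeta values}, arXiv:2406.13630, 2024.

\bibitem[Bou14]{Bou}
O.~Bouillot, \emph{The algebra of multitangent functions}, J. Algebra \textbf{410} (2014), 148--238.

\bibitem[BT15]{BT}
H.~Bachmann and K.~Tasaka, \emph{The double shuffle relations for multiple Eisenstein series}, arXiv:1501.03408, 2015.

\bibitem[Fur11]{Fur}
H.~Furusho, \emph{Double shuffle relation for associators}, Ann. of Math. (2) \textbf{174} (2011), 341--360.

\bibitem[GM04]{GM}
A.~B. Goncharov and Yu.~I. Manin, \emph{Multiple $\zeta$-motives and moduli spaces $\ol{\mc M}_{0,n}$}, Compos. Math. \textbf{140} (2004), 1--14.

\bibitem[Gon02]{Gon}
A.~B. Goncharov, \emph{Periods and mixed motives}, arXiv:math/0202154, 2002.

\bibitem[Hir24]{Hir}
M.~Hirose, \emph{An explicit parity theorem for multiple zeta values via multitangent functions}, arXiv:2403.14604, 2024.

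\bibitem[IKZ06]{IKZ}
K.~Ihara, M.~Kaneko, and D.~Zagier, \emph{Derivation and double shuffle relations for multiple zeta values}, Compos. Math. \textbf{142} (2006), 307--338.

\bibitem[KM26]{KM}
H.~Kawamura and T.~Maesaka, \emph{Kashiwara--Vergne relation for multiple zeta values}, arXiv:2611.37319, 2026.

\bibitem[Rac02]{Rac}
G.~Racinet, \emph{Doubles m\'elanges des polylogarithmes multiples aux racines de l'unit\'e}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{95} (2002), 185--231.

\bibitem[Ren26]{Ren}
M.~Ren, \emph{Double shuffle relations and double antipodes}, arXiv:2607.28163, 2026.

\bibitem[Reu93]{Reu}
C.~Reutenauer, \emph{Free Lie algebras}, Oxford University Press, 1993.

\bibitem[Sou10]{Sou}
I.~Soud\`eres, \emph{Motivic double shuffle}, Int. J. Number Theory \textbf{6} (2010), 339--370.

\end{thebibliography}

\end{document}
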